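\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand\bR{\mathbb{R}}
\newcommand\bS{\mathbb{S}}
\newcommand\bZ{\mathbb{Z}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title[Uniqueness for Isaacs equations]
{On uniqueness and nonuniqueness for uniformly elliptic Isaacs equations with H\"older coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider uniformly elliptic Isaacs equations with main coefficients in $C^{\gamma}$. In dimension $d$ we prove uniqueness of viscosity solutions for $\gamma\geq d/(2d+1)$, whatever the constant of ellipticity. For every $\gamma<1/2$ we construct, in all sufficiently large dimensions, an equation for which uniqueness fails. Thus continuity of the coefficients does not imply uniqueness, and $1/2$ is the least exponent that works in all dimensions. For equations having a solution in $C^{1+\chi}$, the exact dimension-free condition is $\gamma\geq(1-\chi)/(2-\chi)$.
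\end{abstract}

\maketitle

\section{Introduction}

Our aim is to find how much regularity of the coefficients is needed for the uniqueness of viscosity solutions of uniformly elliptic Isaacs equations.

Let $\bS$ be the space of symmetric $d\times d$ matrices, $d\geq2$, with $a:M=\tr(aM)$ and $\|M\|^{2}=M:M$. In a bounded domain $G\subset\bR^{d}$ consider the equation
\begin{equation}\label{isaacs}
F[u]:=\sup_{\alpha\in A}\inf_{\beta\in B}\big[a^{\alpha\beta}(x):D^{2}u+b^{\alpha\beta}(x)\cdot Du-c^{\alpha\beta}(x)u+f^{\alpha\beta}(x)\big]=0 .
\end{equation}
Here $a$ is uniformly nondegenerate, $c\geq0$, and all the data are bounded and uniformly continuous. A continuous function $u$ is a viscosity subsolution if $F[\varphi](x_0)\geq0$ whenever $\varphi\in C^2$ touches $u$ from above at $x_0$. Supersolutions are defined symmetrically, and a solution is both (see \cite{CIL}). All solutions below are understood in this sense.

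Existence and regularity are well understood. In 1999 Crandall, Kocan, Lions, and \'Swi\k{e}ch \cite{CKLS} showed that the Dirichlet problem has a maximal and a minimal solution. By the results of Caffarelli \cite{Ca}, Trudinger \cite{Tr89}, and \'Swi\k{e}ch \cite{Sw}, every solution is in $C^{1+\chi}_{\rm loc}$, with $\chi>0$ depending on $d$ and the ellipticity.

Uniqueness has required more than continuity. Jensen \cite{Je} (1988) treated equations independent of $x$, and Ishii \cite{Is} (1989) Lipschitz coefficients. Ishii and Lions \cite{IL} (1990) allowed $a\in C^{\gamma}$ with $\gamma>1/2$. Trudinger \cite{Tr88,Tr89} went slightly below $1/2$, and Jensen and \'Swi\k{e}ch \cite{JS} (2005) did the same with measurable lower-order terms. In 2014 Krylov \cite{Kr14} gave a different proof for
\begin{equation}\label{krylov}
\gamma=\frac{4-3\chi}{8-4\chi};
\end{equation}
see \cite{Kr17} for the parabolic case. In these works the gain over $1/2$ comes from the exponent $\chi$, and it disappears as $\chi\downarrow0$. Nadirashvili and Vl\u{a}du\c{t} \cite{NV13} showed that for fully nonlinear equations $\chi$ can be arbitrarily small already when $d=5$.

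In the opposite direction, Nadirashvili \cite{Na} (1997) and Safonov \cite{Sa} (1999) disproved uniqueness for linear equations with \emph{measurable} coefficients. As far as we know, it has remained open whether uniqueness can fail for a uniformly elliptic equation with continuous coefficients.

We prove two results. The first is uniqueness under a condition weaker than \eqref{krylov}, which holds for $\gamma=d/(2d+1)$ regardless of the ellipticity. The second is nonuniqueness for every $\gamma<1/2$ in high dimensions. Together they identify the exact dimension-free threshold for each value of $\chi$.

The uniqueness proof starts from the doubling argument of \cite[Section 5.A]{CIL}, in the form given in \cite{Kr14}, where a mollification of the solution is subtracted. With optimized parameters that argument already covers $\gamma>(1-\chi)/(2-\chi)$. The new step is to compare a supersolution with all the multiples $tu$ and to average the Aleksandrov estimate over $t$.

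The counterexample rests on a solution of a constant-coefficient equation with a Cantor singular set of almost full dimension. Producing an operator from a family of Hessians with indefinite differences goes back to Nadirashvili and Vl\u{a}du\c{t} \cite{NV07}. Chu \cite{Ch} recently obtained $C^{1,1}$ solutions with large singular sets by adding localized profiles to a harmonic cubic. For linear equations, Le, Sun, and Tran \cite{LST} amplified Hessians by oscillating in one direction while keeping a saddle in the others. We use ideas of all three kinds, and our nested wells in Section \ref{secw} resemble a supersolution in \cite{ASS}. What is needed in addition is control of the difference of positive multiples of \emph{any two} Hessians, and a device that passes the failure of comparison from each scale to the next.

Section \ref{secmain} states the results, and Section \ref{secuniq} proves the comparison theorem. Sections \ref{secu} and \ref{secw} construct two auxiliary functions, from which the counterexample is assembled in Section \ref{secF}.

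\section{Main results}\label{secmain}

Fix $\delta,\gamma\in(0,1)$ and $K_0<\infty$. Let $\bS_\delta$ be the set of $a\in\bS$ with eigenvalues in $[\delta,\delta^{-1}]$, and put
$$
\cM^{+}(M)=\max_{a\in\bS_\delta}a:M,\qquad \cM^{-}(M)=\min_{a\in\bS_\delta}a:M .
$$

\begin{assumption}\label{ass}
For all $\alpha,\beta,x,y$ we have $a^{\alpha\beta}(x)\in\bS_\delta$, $c^{\alpha\beta}\geq0$,
$$
|b^{\alpha\beta}|,\ c^{\alpha\beta},\ |f^{\alpha\beta}|\leq K_0,\qquad
\|a^{\alpha\beta}(x)-a^{\alpha\beta}(y)\|\leq K_0|x-y|^{\gamma}.
$$
The functions $b^{\alpha\beta},c^{\alpha\beta},f^{\alpha\beta}$ have a common modulus of continuity.
\end{assumption}

\begin{theorem}\label{thmcomp}
Let Assumption \ref{ass} hold, let $\chi\in(0,1)$, and suppose that
\begin{equation}\label{cond}
\frac{\gamma}{1-\gamma}\Big(1+\min\big(2\gamma,\tfrac1d\big)\Big)>1-\chi .
\end{equation}
Let $u\in C(\bar G)\cap C^{1+\chi}_{\rm loc}(G)$ be a solution of \eqref{isaacs}. If $v\in C(\bar G)$ is a supersolution and $v\geq u$ on $\partial G$, then $v\geq u$ in $G$. The symmetric assertion holds for subsolutions.
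\end{theorem}

Condition \eqref{cond} holds for $\gamma\geq(1-\chi)/(2-\chi)$, a number smaller than \eqref{krylov}. For $\gamma\geq d/(2d+1)$ its left-hand side is at least $1$, so it holds for every $\chi>0$. Since every solution lies in some $C^{1+\chi}_{\rm loc}$, we obtain the following.

\begin{corollary}\label{coruniq}
If Assumption \ref{ass} holds with $\gamma\geq d/(2d+1)$ and any $\delta$, then for each $g\in C(\partial G)$ equation \eqref{isaacs} has at most one solution in $C(\bar G)$ equal to $g$ on $\partial G$.
\end{corollary}

The next theorem is the principal result of the article.

\begin{theorem}\label{thmex}
Let $\chi\in(0,1)$ and $0<\gamma<(1-\chi)/(2-\chi)$. For every sufficiently large $d$ there are a smooth bounded convex domain $G\subset\bR^d$ and an equation
\begin{equation}\label{pure}
\sup_{\alpha\in A}\inf_{\beta\in B}a^{\alpha\beta}(x):D^{2}u=0,
\end{equation}
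with countable $A,B$, satisfying Assumption \ref{ass} for some $\delta>0$, such that

(i) the equation has a solution $U\in C^{1+\chi}(\bar G)$;

(ii) for every $g\in C(\partial G)$ sufficiently close to $U$ in the uniform norm, it has at least two solutions in $C(\bar G)$ equal to $g$ on $\partial G$.
\end{theorem}

In (ii) one can take $g=U$, or a suitable polynomial. Let $\gamma_d$ be the infimum of those $\gamma$ for which uniqueness holds for all equations in $\bR^d$ satisfying Assumption \ref{ass} with some $\delta$. The two theorems give the following at once.

\begin{corollary}
(i) We have $\gamma_d\leq d/(2d+1)$ and $\gamma_d\to1/2$ as $d\to\infty$.

(ii) Let $\chi\in(0,1)$. The statement that a solution in $C(\bar G)\cap C^{1+\chi}_{\rm loc}(G)$ is the only solution with its boundary values is true for all $d$ and $\delta$ if and only if $\gamma\geq(1-\chi)/(2-\chi)$.
\end{corollary}

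\begin{remark}
By Corollary \ref{coruniq}, the dimension in Theorem \ref{thmex} must tend to infinity as $\gamma\uparrow1/2$. We do not find the exact value of $\gamma_d$ for a fixed $d\geq3$. Our dimensions are large, and the question whether continuous coefficients suffice in low dimensions remains open.
\end{remark}

The first stage of the construction also has a consequence for constant coefficients.

\begin{theorem}\label{thmLp}
For every $p>0$ there is a uniformly elliptic equation \eqref{pure} with constant coefficients, in a box in $\bR^{85}$, having a solution $u$ with the following properties. It is smooth outside a compact interior null set $\Sigma$, it is twice differentiable at no point of $\Sigma$, the Hausdorff dimension of $\Sigma$ exceeds $85-p$, and $\|D^2u\|^p$ is not integrable near $\Sigma$.
\end{theorem}

Thus neither the integrability exponent of Lin \cite{Lin} nor the codimension bound of \cite{Ch} can be made independent of the ellipticity, even for constant coefficients.

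\section{Proof of Theorem \ref{thmcomp}}\label{secuniq}

Write $\|h\|_{p,B}=(|B|^{-1}\int_B|h|^p)^{1/p}$. We use three known facts about viscosity solutions.

(A) \emph{Interior regularity} \cite{Ca,Tr89,Sw}. If $h$ solves \eqref{isaacs} in $B_2$ and $|h|\leq1$, then $\|h\|_{C^{1+\chi_0}(B_1)}\leq C$. Here $\chi_0>0$ and $C$ depend only on $d$ and the data in Assumption \ref{ass}.

(B) \emph{Weak Harnack inequality and local maximum principle} \cite{Tr88,CC,KS}. There are $p>0$ and $C$ such that, for $r\leq1$ and constant $\Theta\geq0$:
\begin{itemize}
\item if $h\geq0$ and $\cM^-(D^2h)-K_0|Dh|\leq\Theta$ in $B_{2r}$, then $\|h\|_{p,B_r}\leq C(\inf_{B_r}h+\Theta r^2)$;
\item if $\cM^+(D^2h)\geq-\Theta$ in $B_{2r}$, then $\sup_{B_r}h\leq C(\|h\|_{p,B_{2r}}+\Theta r^2)$.
\end{itemize}

(C) \emph{Aleksandrov estimate} \cite[Proposition 2.12]{CCKS}. Let $h\in C(\bar G')$, $h\leq0$ on $\partial G'$, and $\cM^+(D^2h)+K_0|Dh|\geq-f$ in $G'$, with $f\geq0$ bounded and continuous. Then $\sup h\leq C\|f\|_{L_d(\Gamma)}$, where $\Gamma$ is the set of points at which $h^+$ is touched by an affine majorant.

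We treat supersolutions. The order of sup and inf plays no role, so the other case follows by a change of sign. Put $\kappa=\gamma/(1-\gamma)$. Decreasing $\gamma$ if necessary, we may assume that $\kappa\leq1-\chi$, while \eqref{cond} still holds.

Suppose that $\max(u-v)=4m_0>0$. Let $\cK=\{u-v\geq m_0\}$ and fix a domain $G'$ with $\cK\subset G'\Subset G$. Below $r\downarrow0$ and $t\in[1,2]$. The constants $C$ do not depend on $r$ or $t$, and $o(1)$ is uniform in $t$ and in the point. Set
$$
K=r^{\chi-1-\kappa},\qquad\Theta=r^{\kappa+\chi-1}\geq1,\qquad E(y)=r^{-\chi}\osc_{B_{2r}(y)}Du .
$$
Then $E$ is continuous and $E\leq C$ on $\bar G'$. Let $u^{(r)}$ be a standard mollification of $u$ at scale $r$. For $|x-y|\leq r$,
\begin{equation}\label{moll}
|D(u-u^{(r)})(x)|+r|D^2u^{(r)}(x)|+r^2|D^3u^{(r)}(x)|\leq Cr^\chi E(y).
\end{equation}
For $y\in\bar G'$ define
$$
\tilde u(y)=u^{(r)}(y)+\max_{|x-y|\leq r}\Big[(u-u^{(r)})(x)-\frac K2|x-y|^2\Big].
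$$
If $\bar x$ is a maximizer, comparison with $x=y$ and \eqref{moll} give
\begin{equation}\label{disp}
|\bar x-y|\leq Cr^{1+\kappa}E(y)<r,\qquad 0\leq\tilde u-u\leq C\Theta r^2 .
\end{equation}

\begin{lemma}\label{lempucci}
The function $z_t=t\tilde u-v-2m_0$ satisfies in $G'$, in the viscosity sense,
$$
\cM^+(D^2z_t)+K_0|Dz_t|\geq-C\Theta E^{2\gamma}-K_0(t-1)-K_0(t\tilde u-v)^--o(1).
$$
\end{lemma}

\begin{proof}
Let $z_t-\varphi$ have a local maximum at $y$, and let $\bar x$ be as above. Put $h=|\bar x-y|$ and $q=tK(\bar x-y)$. The function
$$
t(u-u^{(r)})(x)-(v-tu^{(r)}+\varphi)(y')-\frac{tK}2|x-y'|^2
$$
has a local maximum at $(x,y')=(\bar x,y)$. By \cite[Theorem 3.2]{CIL} there are $X,Y\in\bS$ such that $(q,X)$ is in the closed superjet of $t(u-u^{(r)})$ at $\bar x$, $(q,Y)$ is in the closed subjet of $v-tu^{(r)}+\varphi$ at $y$, and
$$
X\xi\cdot\xi-Y\xi'\cdot\xi'\leq3tK|\xi-\xi'|^2\quad\text{for all }\xi,\xi' .
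$$
Take for $\xi,\xi'$ the columns of the square roots of $a^{\alpha\beta}(\bar x)$ and $a^{\alpha\beta}(y)$. Using also \eqref{moll}, we find
\begin{multline*}
a^{\alpha\beta}(\bar x):(X+tD^2u^{(r)}(\bar x))-a^{\alpha\beta}(y):(Y+tD^2u^{(r)}(y))\\
\leq C\big(Kh^{2\gamma}+h^\gamma r^{\chi-1}E+hr^{\chi-2}E\big)\leq C\Theta E^{2\gamma}.
\end{multline*}
The last step uses \eqref{disp}, $(1+\kappa)\gamma=\kappa$, and $E\leq C$.

Now subtract the viscosity inequality for $v$ at $y$ from that for $tu$ at $\bar x$. The vectors $q+tDu^{(r)}(\bar x)$ and $q+tDu^{(r)}(y)$ are bounded and differ by $o(1)$. Hence the lower-order terms contribute at most
$$
K_0|D\varphi(y)|-c^{\alpha\beta}(y)(t\tilde u-v)(y)+K_0(t-1)+o(1),
$$
and the lemma follows.
\end{proof}

For small $\bar t>0$, small $r$, and $t\in[1,1+\bar t\,]$, we have $z_t<0$ outside $\cK$ and $\max z_t\geq m_0$. Let $\Gamma_t$ be the set of points where $z_t^+$ is touched by an affine majorant on $G'$. Such a majorant cannot vanish inside $G'$. Hence $z_t>0$ on $\Gamma_t$, $\Gamma_t\subset\cK$, and the slopes of these majorants are bounded by $C$. The set $\{(t,y):y\in\Gamma_t\}$ is closed. By (C) and Lemma \ref{lempucci}, we can fix $\bar t$ so that for all small $r$
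\begin{equation}\label{abp}
(m_0/2)^d\leq C\Theta^d\int_{\Gamma_t}E^{2\gamma d}\,dy,\qquad t\in[1,1+\bar t\,].
\end{equation}

The point is that the sets $\Gamma_t$ are almost disjoint where $E$ is not small.

\begin{lemma}\label{lemdisj}
If $y\in\Gamma_t\cap\Gamma_{t'}$, then $|t-t'|E(y)\leq Cr^\kappa$.
\end{lemma}

\begin{proof}
Assume $t\ne t'$, and center all balls at $y$. Let $l_t$ be the majorant touching $z_t$ at $y$. The function $l_t-z_t$ is nonnegative and vanishes at $y$. By Lemma \ref{lempucci} and (B), $\|l_t-z_t\|_{p,B_{8r}}\leq C\Theta r^2$, and the same holds for $t'$. Since $z_t-z_{t'}=(t-t')\tilde u$, we conclude from \eqref{disp} that, with $l=(l_t-l_{t'})/(t-t')$,
$$
|t-t'|\,\|u-l\|_{p,B_{8r}}\leq C\Theta r^2 .
$$
The function $u-l$ solves an Isaacs equation with the same $a$, with $b=c=0$, and with the free terms $b^{\alpha\beta}\cdot Du-c^{\alpha\beta}u+f^{\alpha\beta}$. These are bounded and equicontinuous near $\cK$. So (A), rescaled, and (B) give
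$$
r^{1+\chi}E(y)\leq C\sup_{B_{4r}}|u-l|+Cr^2\leq C\|u-l\|_{p,B_{8r}}+Cr^2 .
$$
It remains to note that $r^2\leq\Theta r^2=r^{1+\chi+\kappa}$.
\end{proof}

Integrate \eqref{abp} in $t$ and put $\nu=\min(1,2\gamma d)$. By Lemma \ref{lemdisj},
$$
\bar t\,(m_0/2)^d\leq C\Theta^d\int_{\cK}E^{2\gamma d}\min(1,r^\kappa/E)\,dy\leq Cr^{d(\kappa+\chi-1)+\kappa\nu}.
$$
The last exponent is positive by \eqref{cond}. Letting $r\downarrow0$ gives a contradiction. \qed

\section{A solution with a large singular set}\label{secu}

We build a function $u$ by adding finer and finer oscillations. At each step the Hessian in one block of variables is almost traceless and records the position of the point. The next oscillation is slow in that block and fast in most of the others.

Fix $\chi\in(0,1)$ and positive integers $m,n_0$ such that, with $n=m(n_0+4)$,
\begin{equation}\label{mn}
(1+\chi)(m-2)>m,\qquad n_0(n_0+1)/2\geq n+2 .
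\end{equation}
In particular $m\geq5$. Split the coordinates of $\bR^n$ into $m$ blocks $I_j$, where $j\in\bZ$ and $I_{j+m}=I_j$. The block $I_j$ consists of a set $J_j$ of $n_0$ coordinates, a triple of coordinates $s_j$, and one more coordinate $r_j$. For a matrix $M$, we denote by $M^J$ its principal submatrix corresponding to $J$. At step $k$ the coordinates in $I_{k-1}\cup I_{k-2}$ are called \emph{passive}, and the others \emph{active}.

There are two small parameters: $\eps$ is chosen first, and then $\eta$. In this section and the next, the positive constants $C,c$ and those in $O(\cdot)$ do not depend on $\eps$, $\eta$, or the step. Constants $C_*$ may depend on $\eps$ and $\eta$. By $o(1)$ we mean a quantity tending to zero, uniformly in everything else, as $\eta\downarrow0$ with $\eps$ fixed.

\subsection*{Scales}
Put
$$
\ell=(\eta^{m-2}/100)^{1/m},\quad\sigma=\ell^{1+\chi},\quad\mu=\sigma\ell^{-2},\quad\tau=100\sigma,\quad\rho=\sigma\eta^{-2}.
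$$
By \eqref{mn},
\begin{equation}\label{small}
\rho\geq\mu\to\infty,\qquad\tau/\eta\to0,\qquad\tau\rho\to0,\qquad\mu^m=\tau^2\rho^{m-2}.
\end{equation}
Let $R_k$ be the diagonal matrix with entries $1/10$ at the coordinates passive at step $k$, and $\eta$ at the active ones. Define diagonal matrices $\Lambda_k$, $k\in\bZ$, equal to a scalar $\ell_{kj}$ on $I_j$, by $\Lambda_k=\Lambda_{k-1}R_k$ and $\ell_{jj}=\ell^j$. This is consistent, and $\Lambda_{k+m}=\ell^m\Lambda_k$. The numbers $h_{kj}=\sigma^k\ell_{kj}^{-2}$ satisfy
\begin{equation}\label{h}
h_{jj}=\mu^j,\qquad h_{j+1,j}=\tau\mu^j,\qquad h_{j+i,j}=\tau^2\rho^{i-2}\mu^j\quad(2\leq i\leq m).
\end{equation}
By \eqref{small} we always have $h_{kj}\leq\mu^k$, that is, $\ell_{kj}\geq\ell^k$.

\subsection*{Profiles}
The following objects depend on their index only modulo $m$.

The cubic $z_1(z_2^2+\dots+z_{n_0}^2)-(n_0-1)z_1^3/3$ in the variables of $J_j$ is harmonic, and its Hessian is an injective linear function of these variables. By \eqref{mn} we can choose harmonic quadratic forms $q_j$ and $q_{ja}$, $a\notin J_j$, in the same variables, whose Hessians are linearly independent modulo the Hessians of this cubic. Let $\pi_j$ be the cubic plus $\sum_{a\notin J_j}z_aq_{ja}$, and put
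$$
p_j=q_j+\pi_j,\qquad T_j(z)=(D^2p_j(z))^{J_j}.
$$
Then $T_j$ is affine and traceless. By linear independence, for $t,t'\geq0$ and $|z|_\infty,|z'|_\infty\leq4$,
\begin{equation}\label{enc}
\|tT_j(z)-t'T_j(z')\|\geq c\big(|t-t'|+(t+t')|z-z'|\big).
\end{equation}
In particular, $T_j(z)$ has an eigenvalue $\geq c$ and an eigenvalue $\leq-c$. Every nonzero second derivative of $p_j$ involves a variable of $J_j$.

For $s\in\bR^3$ let
$$
H(s)=\cos(s^1-s^2)+\cos(s^2-s^3)+\cos(s^3-s^1).
$$
We have $\Delta H=-2H$. The off-diagonal entries of $D^2H$ are the three cosines, which never vanish together. By periodicity there is $b_0>0$ such that
\begin{equation}\label{H}
H\leq b_0\Rightarrow\lambda_{\max}(D^2H)\geq b_0,\qquad H\geq-b_0\Rightarrow\lambda_{\min}(D^2H)\leq-b_0 .
\end{equation}

\begin{lemma}\label{lemsites}
There are a set $Z_k\subset\bR^n$ and a smooth function $\omega_k$, both periodic in the coordinates active at step $k$, with the following properties. The points of $Z_k$ have zero passive coordinates and are at $|\cdot|_\infty$-distance at least $10$ from each other. The function $\omega_k$ depends only on the active coordinates, and $D_{r_kr_k}\omega_k(z)=-1$ unless, for some $\nu\in Z_k$, all active coordinates of $z-\nu$ are at most $10^{-3}$ in absolute value.
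\end{lemma}

\begin{proof}
Write the active coordinates as $(z',r)$ with $r=r_k$, and let $\Pi$ be ten times the integer lattice in the space of $z'$. Take a smooth $\Pi$-periodic partition of unity $\lambda_1(z'),\dots,\lambda_L(z')$, with $\lambda_i$ supported within distance $10^{-3}$ of some $\nu_i'+\Pi$. Take a smooth $10L$-periodic function $\omega$ with $\omega''=-1$ outside the $10^{-3}$-neighborhood of $10L\bZ$. Then
$$
Z_k=\bigcup_i(\nu_i'+\Pi)\times(10i+10L\bZ),\qquad\omega_k=\sum_i\lambda_i(z')\omega(r-10i)
$$
have the required properties.
\end{proof}

Fix smooth functions $\zeta,\bar\zeta$ with values in $[0,1]$. We require that $\zeta=1$ near $[-3,3]^n$ and $\bar\zeta=1$ on $[-1/2,1/2]^n$, and that their supports lie in $(-4,4)^n$ and $(-1,1)^n$, respectively. Put $\tilde p_k=(1-\mu^{-m})q_k+(1-\ell^m\mu^{-m})\pi_k$ and, with $H=H(s_k(z))$,
$$
\psi_k(z)=H+\sum_{\nu\in Z_k}\zeta(z-\nu)\Big[\eps\tilde p_k(z-\nu)+H\big(\cosh(\eps r_k(z-\nu))-1\big)\Big].
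$$
Thus $\psi_k-H=O(\eps)$ in $C^3$. On $\nu+[-3,3]^n$ we have
\begin{equation}\label{psicell}
\psi_k=\eps\tilde p_k(z-\nu)+H\cosh(\eps r_k(z-\nu)),\qquad D_{r_kr_k}\psi_k=O(\eps^2).
\end{equation}
Let $a_\eps$ be the diagonal matrix with entries $2\eps^{-2}$ at all the coordinates $r_j$, and $1$ elsewhere. The operator $a_\eps:D^2$ annihilates $p_k$ and the function \eqref{psicell}, also after any scaling that is scalar on each block.

\subsection*{The iteration}
We define closed boxes, called \emph{cells} of level $k\geq-1$, together with an affine map $y_k$ on each of them and functions $u_k$. The only cell of level $-1$ is $\Lambda_{-1}[-3,3]^n$. On it put
$$
y_j(x)=\Lambda_j^{-1}x\quad(-m\leq j\leq-1),\qquad u_{-1}=\eps\sum_{j=-m}^{-1}\sigma^jp_j(y_j).
$$
For $k\geq0$, on each cell of level $k-1$ set
$$
z_k=R_k^{-1}y_{k-1},\qquad\zeta_k=\bar\zeta(y_{k-1}),\qquad\phi_k=\sigma^k\zeta_k\psi_k(z_k).
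$$
Extend $\zeta_k$ and $\phi_k$ by zero, and let $u_k=u_{k-1}+\phi_k$. The cells of level $k$ inside the given cell are the sets $\{z_k\in\nu+[-3,3]^n\}$, for those $\nu\in Z_k$ for which
\begin{equation}\label{adm}
R_k(\nu+[-3,3]^n)\subset(-1/2,1/2)^n .
\end{equation}
On such a cell, with center $\bar x$, put
\begin{equation}\label{align}
y_k=z_k-\nu+\mu^{-m}y_{k-m}(\bar x).
\end{equation}

By induction, $y_k$ has linear part $\Lambda_k^{-1}$, $|y_k|_\infty\leq4$, and $y_k=z_k-\nu+o(1)$. The \emph{core} $\{|y_k|_\infty\leq1\}$ of the cell therefore lies in $\{|z_k-\nu|_\infty\leq2\}$. Its distance from the complement of the cell is at least $\ell^k$. The function $\phi_{k+1}$ is smooth and supported in the interiors of the cores of level $k$.

Each differentiation of $\phi_k$, up to third order, in a variable of $I_j$ costs a factor $C\ell_{kj}^{-1}$. In particular,
\begin{equation}\label{der}
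|D^p\phi_k|\leq C\sigma^k\ell^{-pk}\ \ (0\leq p\leq3),\qquad|D^2u_k|\leq C\mu^k,\qquad|D^3u_k|\leq C(\mu/\ell)^k .
\end{equation}
Since $\sigma=\ell^{1+\chi}$, the limit $u=\lim u_k$ belongs to $C^{1+\chi}$.

Fix a cell $Q$ of level $0$, and let $\Sigma$ be the set of points of $Q$ that lie in cells of all levels. The \emph{depth} of $x\in Q\setminus\Sigma$ is the least $k\geq1$ such that $x$ is in no cell of level $k$. If $x$ has depth at most $k$, then $u=u_k$ within distance $\ell^k$ of $x$.

The shift in \eqref{align} is chosen to make the following identities exact.

\begin{lemma}\label{lemcell}
On every cell of level $k$ we have $a_\eps:D^2u_k=0$ and
$$
(D^2u_k)^{J_j}=\eps\mu^jT_j(y_j),\qquad k-m<j\leq k .
$$
\end{lemma}

\begin{proof}
This is clear for $k=-1$. On a cell of level $k\geq0$ we have $\zeta_k=1$ and \eqref{psicell} applies. So $\phi_k$ is annihilated by $a_\eps:D^2$ and changes only the block $J_k$ among the blocks $J_j$. Write $T_k(z)=T^0+T^1z$ and $z=z_k-\nu$. Since $y_{k-m}=y_{k-m}(\bar x)+\ell^mz$, this block becomes
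\begin{multline*}
\eps\mu^{k-m}\big[T^0+T^1(y_{k-m}(\bar x)+\ell^mz)\big]\\
+\eps\mu^k\big[(1-\mu^{-m})T^0+(1-\ell^m\mu^{-m})T^1z\big]=\eps\mu^kT_k(y_k).\qedhere
\end{multline*}
\end{proof}

Consequently, at a point of depth $k$,
\begin{equation}\label{blocks}
(D^2u)^{J_j}=\eps\mu^jT_j(y_j)+O(h_{kj}),\qquad k-m\leq j<k .
\end{equation}
Taking $j=k-1$, we see that at such a point
\begin{equation}\label{saddle}
\lambda_{\max}(D^2u)\geq c\eps\mu^{k-1},\qquad\lambda_{\min}(D^2u)\leq-c\eps\mu^{k-1}.
\end{equation}

If $x\in\Sigma$, then $x$ lies in a core of each level $k\geq0$, and $|u-u_k|\leq C\sigma^{k+1}$. By Lemma \ref{lemcell}, there are vectors $h_\pm$ of length $\ell^k$, along eigenvectors of $T_k(y_k(x))$, such that
\begin{equation}\label{second}
\pm\big[u(x+h_\pm)+u(x-h_\pm)-2u(x)\big]\geq c\eps\sigma^k=c\eps|h_\pm|^{1+\chi}.
\end{equation}
Hence no $C^2$ function touches $u$ at $x$ from either side.

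\begin{lemma}\label{lempair}
There is $\delta>0$, depending on $\eps$ and $\eta$, such that for any $x,x'\in Q\setminus\Sigma$ and $t,t'\geq0$ some $a\in\bS_\delta$ satisfies
$$
a:\big(tD^2u(x)-t'D^2u(x')\big)=0 .
$$
\end{lemma}

\begin{proof}
Let $M$ be the matrix in parentheses. It suffices to find a block $J=J_j$ such that
\begin{equation}\label{crit}
|\tr M^J|\leq\tfrac12\|M^J\|,\qquad|a_\eps:M|\leq C_*\|M^J\| .
\end{equation}
Indeed, if $M^J=0$, take $a=a_\eps$. Otherwise let $I^J$ be the identity on the block, and extend $I^J$ and $M^J$ by zero. Then $a=I^J-\lambda M^J/\|M^J\|+a_\eps/(4C_*)$ annihilates $M$ for some $|\lambda|\leq3/4$, and it is uniformly elliptic.

Let $j+1$ and $j'+1$ be the depths of $x$ and $x'$. By symmetry we may assume that $j'-j\equiv i\pmod m$ with $0\leq i\leq m-2$. By Lemma \ref{lemcell}, on any cell of level $j$,
\begin{equation}\label{univ}
\mu^{-j}(D^2u_{j+1})^{J_j}=\eps T_j(y_j)+\sigma P_j(y_j),\qquad\mu^{-j}a_\eps:D^2u_{j+1}=P_j'(y_j).
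\end{equation}
Here $P_j$ is the $J_j$-block of the Hessian of $\bar\zeta(y)\psi_{j+1}(R_{j+1}^{-1}y)$. The smooth functions $P_j,P_j'$ are the same for all cells and depend only on $j$ modulo $m$. As $J_j$ is passive at step $j+1$, we have $|P_j|+\eta|DP_j|\leq C$.

\emph{Case 1: $i=0$.} Absorb the factors $\mu^j,\mu^{j'}$ into $t,t'$. Put $y=y_j(x)$, $y'=y_{j'}(x')$, and $\Delta=|t-t'|+(t+t')|y-y'|$. By \eqref{enc} and \eqref{univ}, $M^{J_j}$ is a traceless matrix of norm at least $c\eps\Delta$, plus $O(\sigma\eta^{-1}\Delta)$. Also $|a_\eps:M|\leq C_*\Delta$. This gives \eqref{crit}.

\emph{Case 2: $i=1$.} If $x'$ is not in a core of level $j'$, then $D^2u(x')=D^2u_{j'}(x')$. We then use \eqref{univ} at level $j'-1$ and argue as in Case 1.

Let $x'$ be in a core. Put $y=y_j(x)$ and $y'=y_{j'-1}(x')$. Then $R_{j+1}^{-1}y'\in\nu+[-2,2]^n$ for some $\nu$ satisfying \eqref{adm}, whereas $R_{j+1}^{-1}y\notin\nu+[-3,3]^n$. Hence $|y-y'|\geq\eta$. Absorb $\mu^j,\mu^{j'-1}$ into $t,t'$. By \eqref{enc}, \eqref{blocks}, and \eqref{h}, $M^{J_j}$ is a traceless matrix of norm at least $c\eps\eta(t+t')$, plus $O(\tau(t+t'))$. Since $|a_\eps:M|\leq C_*(t+t')$, we get \eqref{crit}.

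\emph{Case 3: $2\leq i\leq m-2$.} Absorb $\mu^j,\mu^{j'}$ into $t,t'$, and put $\xi_i=\mu^{-i}(1+\tau^2\rho^{i-1})$. By \eqref{blocks} and \eqref{h},
\begin{align*}
M^{J_j}&=t\eps T_j(y_j(x))+O(t\tau+t'\xi_i),\\
M^{J_{j'}}&=-t'\eps T_{j'}(y_{j'}(x'))+O(t'\tau+t\xi_{m-i}).
\end{align*}
By \eqref{small},
$$
\xi^2:=\xi_i\xi_{m-i}=\mu^{-m}+\rho^{i+1-m}+\rho^{1-i}+\tau^2=o(1).
$$
Either $t'\xi_i\leq\xi t$ or $t\xi_{m-i}\leq\xi t'$. In the first event $M^{J_j}=t(\eps T_j+o(1))$ and $t'\leq C_*t$, so \eqref{crit} holds for $J_j$. In the second it holds for $J_{j'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmLp}]
Take $\chi=3/4$, $m=5$, and $n_0=13$, so that $n=85$. By the minimax theorem,
\begin{align}
F_0(M):={}&\sup_{x'\in Q\setminus\Sigma}\inf\{a:M\mid a\in\bS_\delta,\ a:D^2u(x')\geq0\}\notag\\
={}&\sup_{x'\in Q\setminus\Sigma}\ \sup_{t\geq0}\cM^-(M-tD^2u(x')).\label{minimax}
\end{align}
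The sets under the infimum are nonempty by Lemma \ref{lempair}. By separability, the supremum and each infimum can be taken over sequences, so $F_0$ has the form \eqref{pure}. For $x\notin\Sigma$, Lemma \ref{lempair} gives $F_0(D^2u(x))\leq0$, and the choice $x'=x$, $t=1$ gives equality. On $\Sigma$ there are no test functions. Hence $u$ is a solution.

The cells of level $k$ fill a fraction between $c$ and $1/2$ of each cell of level $k-1$, with $c$ independent of $\eta$. So $\Sigma$ is null, and the points of depth $k$ have measure at least $c^k|Q|/2$. By \eqref{saddle}, $\|D^2u\|^p$ is not integrable once $c\mu^p>1$.

Finally, take the probability measure on $\Sigma$ that gives equal masses to cells of the same level. If $m$ divides $k$, these cells are disjoint translates of $\ell^kQ$. So balls of radius $\ell^k$ have mass at most $C_*(\ell^n/c)^k$, and $\dim\Sigma\geq n-\log c/\log\ell$. It remains to take $\eta$ small.
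\end{proof}

\section{An auxiliary function with an interior minimum}\label{secw}

Let $\chi,\gamma$ be as in Theorem \ref{thmex}, and keep the notation of Section \ref{secu}. Put
$$
\theta=\ell^{\gamma/(1-\gamma)},\qquad e_k=(\theta\mu)^k,\qquad N=\lceil\eps^{-2}\theta^{-1}\rceil .
$$
The condition $\gamma<(1-\chi)/(2-\chi)$ means exactly that $\theta\mu\to\infty$ as $\eta\downarrow0$. Since $1/\theta\leq\mu\leq\rho$,
\begin{equation}\label{N}
N\theta\leq2\eps^{-2},\qquad N^2\theta\tau=o(1).
\end{equation}

For $X=(x^1,\dots,x^N)\in Q^N$ set
$$
U(X)=\sum_iu(x^i).
$$
Call $X$ \emph{regular} if no $x^i$ is in $\Sigma$. We construct a function $w$ that has an interior minimum, although at regular points $D^2w-tD^2U$ has a negative eigenvalue for \emph{every} $t\in\bR$. The parameter $t$ is forced on us by the homogeneity of \eqref{pure}. The $N$ copies serve to handle all values of $t$ at once.

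On the cells of level $k-1\geq0$ put $\Omega_k=\omega_k(z_k)$. On $Q=\{z_0\in\nu+[-3,3]^n\}$ put
$$
\Omega_0=-\tfrac12r_0(z_0-\nu)^2-6\bar\zeta\big(10^3(z_0-\nu)\big).
$$
For $k\geq1$, call $x$ \emph{$k$-central} if $z_k(x)$ is in the exceptional set of Lemma \ref{lemsites}. Call $x\in Q$ \emph{$0$-central} if $|z_0-\nu|_\infty\leq10^{-3}$. In both cases $D_{r_kr_k}\Omega_k=-\ell^{-2k}$ at points that are not $k$-central. For $k\geq1$ define
$$
\Psi_k=\sigma^{-k}(u-u_{k-1}),\qquad S_k(X)=\sum_i\Psi_k(x^i),
$$
$$
w_k(X)=(\theta\sigma)^k\Big(\frac12S_k(X)^2+\sum_i\Omega_k(x^i)\Big)\prod_i\zeta_k(x^i).
$$
Finally, let $w_0=\sum_i\Omega_0(x^i)$ and $w=\sum_{k\geq0}w_k$.

By \eqref{der}, $|\Psi_k|\leq C$ and $|D\Psi_k|\leq C\ell^{-k}$. In the variables $x/\ell^k$, the functions $\Psi_k$, $\zeta_k$, and $\zeta_k\Omega_k$ are bounded in $C^{1+\chi}$ uniformly in $k$. Hence $\|w_k\|_{C^{1+\chi}}\leq C_*\theta^k$ and $w\in C^{1+\chi}(Q^N)$. Furthermore, $\min\Omega_0\leq-6$, while $\Omega_0\geq-9/2$ on $\partial Q$, and $|w-w_0|\leq CN^2\theta\sigma=o(1)$. Therefore
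\begin{equation}\label{min}
\min_{\partial(Q^N)}w\geq\min_{Q^N}w+1 .
\end{equation}

For the rest of the section fix a regular $X$, and let $k$ be the least of the depths of its components. Then $w_l=0$ near $X$ for $l>k$. Denote by $D_i^2$ the Hessian with respect to $x^i$, and put
$$
t_j=\sum_{l=1}^j\theta^lS_l(X),\qquad P_{ij}=D_i^2(w_0+\dots+w_j)(X)-t_jD^2u(x^i).
$$

\begin{lemma}\label{lemP}
Let $0\leq j\leq k$. If $j=k$, assume that $|y_{k-1}(x^i)|_\infty<1/2$ for all $i$. Then $\|P_{ij}\|\leq C_0e_j$, with $C_0$ independent of $\eps$ and $\eta$. If $x^i$ is not $j$-central, then $(P_{ij})_{r_jr_j}\leq-e_j/2$.
\end{lemma}

\begin{proof}
For $1\leq l\leq j$ we have $\zeta_l=1$ near every component of $X$. Hence
$$
P_{ij}=D^2\Omega_0+\sum_{l=1}^j\Big[(\theta\sigma)^l\big(D^2\Omega_l+D\Psi_l\otimes D\Psi_l\big)-\theta^lS_lD^2u_{l-1}\Big].
$$
The first term in the brackets is $O(e_l)$. The second is $O(N\theta e_{l-1})=o(1)e_l$, by \eqref{der} and \eqref{N}. Since $e_{j-1}=o(1)e_j$, the norm estimate follows. For $j\geq1$ we have
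$$
\ell^jD_{r_j}\Psi_j=(D_{r_j}\psi_j)(z_j)+o(1)=O(\eps)+o(1).
$$
So at a noncentral point the entry in question is $e_j(-1+O(\eps^2)+o(1))$.
\end{proof}

\begin{lemma}\label{lemneg}
If $\eps$, and then $\eta$, are small enough, then for all $t\in\bR$
$$
\lambda_{\min}\big(D^2w-tD^2U\big)(X)\leq-e_{k-3}/4 .
$$
\end{lemma}

\begin{proof}
It suffices to find such an eigenvalue in a principal submatrix. By \eqref{h} and \eqref{small}, $h_{lj}\leq\tau\mu^j$ for $j<l\leq j+3$. Together with \eqref{der}, this shows that at a point of depth at most $j+3$ with $|y_{j-1}|_\infty<1/2$,
\begin{equation}\label{loc}
(D^2u)^{I_j}=\mu^j\big[(D^2\psi_j)^{I_j}(z_j)+o(1)\big].
\end{equation}

\emph{Step 1.} Let $x^i$ have depth $k$, and let $\max(k-3,0)\leq j<k$. We claim that the assertion holds if
\begin{equation}\label{alt}
|t-t_j|\geq C_1\eps^{-1}\theta^j\qquad\text{or}\qquad x^i\text{ is not $j$-central},
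\end{equation}
where $C_1$ is a suitable constant.

Let $j<l\leq k$. At $x^i$, the first derivatives of $\zeta_l,\Omega_l,\Psi_l$ in the variables of $I_j$ are $O(\ell_{lj}^{-1})$. Their second derivatives in these variables are $O(\sigma^{-l}\tau\mu^j)$, and $\ell_{lj}^{-2}\leq\sigma^{-l}\tau\mu^j$. Hence, by \eqref{N},
$$
(D_i^2w_l)^{I_j}=O(N^2\theta^l\tau\mu^j)=o(1)e_j .
$$
With $t'=(t-t_j)\theta^{-j}$, \eqref{loc} now gives
$$
e_j^{-1}\big(D_i^2(w-tU)\big)^{I_j}=e_j^{-1}P_{ij}^{I_j}-t'(D^2\psi_j)^{I_j}+(1+|t'|)\,o(1).
$$
The point $x^i$ lies in a cell of level $j$. By \eqref{psicell}, $(D^2\psi_j)^{J_j}$ has eigenvalues $\geq c\eps$ and $\leq-c\eps$ there. So, for $C_1$ large in terms of $C_0$ and $c$, the right-hand side has an eigenvalue $\leq-1$ whenever $|t'|\geq C_1/\eps$. If $|t'|\leq C_1/\eps$ and $x^i$ is not $j$-central, then by Lemma \ref{lemP} and \eqref{psicell} its $r_jr_j$ entry is at most $-1/2+O(\eps)+o(1)\leq-1/4$. This proves the claim.

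\emph{Step 2.} Suppose that, for a component $x^i$ of depth $k$, some coordinate $a$ of $y_{k-1}(x^i)$ exceeds $1/4$ in absolute value. Let $j$ be the largest integer in $[0,k-1]$ such that $j=0$ or $a$ is active at step $j$. Then $j\geq k-3$. At a step $l$ at which $a$ is passive, $(y_l)_a=10(y_{l-1})_a+o(1)$. Therefore $|(y_j)_a|\geq1/400-o(1)$. Thus $x^i$ is not $j$-central, and Step 1 applies.

\emph{Step 3.} We may now assume that all components of depth $k$ satisfy $|y_{k-1}|_\infty\leq1/4$. The other components lie in cells of level $k$, so Lemma \ref{lemP} applies with $j=k$. By Step 1 we may also assume that
\begin{equation}\label{window}
|t-t_{k-1}|\leq C_1\eps^{-1}\theta^{k-1}.
\end{equation}
Put $t'=(t-t_k)\theta^{-k}$ and $C_2=2(C_0+1)/b_0$. For every $i$,
\begin{equation}\label{last}
D_i^2(w-tU)=P_{ik}-t'\theta^kD^2u(x^i).
\end{equation}

Let $|t'|\leq C_2$, and take $x^i$ of depth $k$. It is not $k$-central. Otherwise, since the passive coordinates of $z_k$ are at most $5/2$, we would have $z_k\in\nu+[-3,3]^n$ with $\nu$ satisfying \eqref{adm}, and $x^i$ would lie in a cell of level $k$. By Lemma \ref{lemP} and \eqref{loc}, the $r_kr_k$ entry of \eqref{last} is at most $e_k(-1/2+O(\eps)+o(1))\leq-e_k/4$.

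Let $t'>C_2$. Then $\theta^kS_k=t_k-t_{k-1}<t-t_{k-1}$. By \eqref{window} and the choice of $N$,
$$
S_k\leq C_1\eps^{-1}\theta^{-1}\leq C_1\eps N\leq b_0N/2 .
$$
So $\Psi_k(x^i)\leq b_0/2$ for some $i$. Since $\Psi_k=H(s_k(z_k))+O(\eps)+o(1)$, we have $H\leq b_0$ at this component. We claim that
$$
\lambda_{\max}(D^2u(x^i))\geq b_0\mu^k/2 .
$$
If the depth of $x^i$ is $k$ or $k+1$, this follows from \eqref{loc} and \eqref{H}. If it is larger, this follows from \eqref{saddle}, because $\eps\mu\to\infty$. Hence \eqref{last} has an eigenvalue at most $(C_0-C_2b_0/2)e_k=-e_k$.

The case $t'<-C_2$ is symmetric.
\end{proof}

\section{Proof of Theorem \ref{thmex}}\label{secF}

Fix $\eps$ and $\eta$, and with them $N$, so that the results of Sections \ref{secu} and \ref{secw} hold. From now on the constants $C,c$ may depend on these parameters. We give the proof for $d=Nn$. For larger $d$, append variables $x'$ ranging over $[-1,1]^{d-Nn}$, keep $U$ independent of them, and add $|x'|^2$ to $w$. The argument is then unchanged.

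By \eqref{min} there are a smooth convex domain $G\Subset\operatorname{int}Q^N$ and a point $X_0\in G$ such that
\begin{equation}\label{minG}
w\geq w(X_0)+1/2\quad\text{on }\partial G .
\end{equation}

\subsection*{Estimates at regular points}
Let $X$ be regular, and let $k\leq l$ be the least and the greatest depths of its components. By \eqref{der} and \eqref{saddle}, at $X$ we have
\begin{equation}\label{U}
\|D^2U\|\leq C\mu^l,\qquad\lambda_{\max}(D^2U)\geq c\mu^l,\qquad\lambda_{\min}(D^2U)\leq-c\mu^l .
\end{equation}
For $1\leq j\leq k$, the Hessian $D^2w_j$ equals $\theta^jS_j\prod_i\zeta_j(x^i)\,D^2U$ up to $O(e_j)$. Hence
\begin{equation}\label{W}
D^2w(X)=t_*D^2U(X)+P,\qquad|t_*|\leq C,\quad\|P\|\leq Ce_k .
\end{equation}

Let $M=D^2w(X)-tD^2U(X)$ and $\Delta=e_k+|t-t_*|\mu^l$, so that $\|M\|\leq C\Delta$. Lemma \ref{lemneg} gives $\lambda_{\min}(M)\leq-ce_k$. By \eqref{U} and \eqref{W}, also $\lambda_{\min}(M)\leq Ce_k-c|t-t_*|\mu^l$. A convex combination of these two bounds yields $\lambda_{\min}(M)\leq-c\Delta$. Test $M$ against $\delta I+\xi\otimes\xi$, where $\xi$ is a corresponding unit eigenvector. Since $\mu^l\geq e_k$, for small $\delta$ we obtain
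\begin{equation}\label{strict}
\cM^-\big(D^2w(X)-tD^2U(X)\big)\leq-c(1+|t|)e_k,\qquad t\in\bR .
\end{equation}
Fix such a $\delta$, small enough for Lemma \ref{lempair} as well. Applying that lemma to each component, we get, for all regular $X,Y$,
\begin{equation}\label{pairU}
\cM^-\big(t'D^2U(X)-tD^2U(Y)\big)\leq0,\qquad t,t'\geq0 .
\end{equation}

\subsection*{The equation}
Put $\varkappa(r)=\min(r^\gamma,\delta/2)$ and define
\begin{equation}\label{F}
F(M,X)=\sup_Y\inf_{a,a'}\big(a+\varkappa(|X-Y|)a'\big):M .
\end{equation}
Here $Y$ runs over the regular points, $a$ over the matrices in $\bS_\delta$ with $a:D^2U(Y)\geq0$, and $a'$ over the symmetric matrices with $\|a'\|\leq1$. By separability we may again restrict the supremum and each infimum to sequences. Thus $F$ has the form \eqref{pure}, with coefficients in $\bS_{\delta/2}$ that are $\gamma$-H\"older with constant $1$. As in \eqref{minimax},
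$$
F(M,X)=\sup_Y\ \sup_{t\geq0}\Big[\cM^-(M-tD^2U(Y))-\varkappa(|X-Y|)\|M\|\Big].
$$

\begin{lemma}\label{lemsuper}
The function $U$ is a solution of $F(D^2U,X)=0$ in $G$. For small $\eps_1>0$, the function $V=U+\eps_1w$ is a supersolution.
\end{lemma}

\begin{proof}
If $X$ is not regular, apply \eqref{second} to a component lying in $\Sigma$. Since $w\in C^{1+\chi}$, for small $\eps_1$ no $C^2$ function touches $U$ or $V$ at $X$.

Let $X$ be regular, with $k,l$ as above. Then $F(D^2U(X),X)\leq0$ by \eqref{pairU}, and the choice $Y=X$, $t=1$ gives equality. It remains to show that, for all regular $Y$ and all $t\geq0$,
\begin{equation}\label{goal}
\cM^-\big(D^2V(X)-tD^2U(Y)\big)\leq\varkappa(|X-Y|)\|D^2V(X)\| .
\end{equation}
Put $\lambda=\eps_1e_k\mu^{-l}$, so that $\lambda\leq\eps_1\theta^l$. Let $c_1\in(0,1)$ be a small constant.

Suppose first that $|X-Y|\leq c_1\lambda\ell^l$. Within distance $\ell^l$ of each component of $X$ we have $u=u_l$. So \eqref{der} gives $\|D^2U(X)-D^2U(Y)\|\leq Cc_1\eps_1e_k$. With $t'=(t-1)/\eps_1$,
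$$
D^2V(X)-tD^2U(Y)=\eps_1(D^2w-t'D^2U)(X)+t\big(D^2U(X)-D^2U(Y)\big).
$$
Since $t\leq1+|t'|$, \eqref{strict} shows that the left-hand side of \eqref{goal} is at most $(Cc_1-c)\eps_1(1+|t'|)e_k$. We fix $c_1$, independently of $\eps_1$, so that this is negative.

Now let $|X-Y|>c_1\lambda\ell^l$. By \eqref{W}, $D^2V=(1+\eps_1t_*)D^2U+\eps_1P$. For small $\eps_1$, \eqref{pairU} then bounds the left-hand side of \eqref{goal} by $C\eps_1e_k=C\lambda\mu^l$, while \eqref{U} gives $\|D^2V(X)\|\geq c\mu^l$. So it suffices to have $\varkappa(|X-Y|)\geq C'\lambda$ for a certain constant $C'$ independent of $\eps_1$. Since $\ell^\gamma=\theta^{1-\gamma}$,
$$
|X-Y|^\gamma\geq(c_1\lambda)^\gamma\theta^{l(1-\gamma)}\geq c_1^\gamma\eps_1^{\gamma-1}\lambda .
$$
Also $\delta/2\geq\lambda\delta/(2\eps_1)$. Both bounds exceed $C'\lambda$ if $\eps_1$ is small.
\end{proof}

\subsection*{Two solutions}
Assertion (i) of the theorem is contained in Lemma \ref{lemsuper}. To prove (ii), let $g\in C(\partial G)$ satisfy $|g-U|\leq\eps_1/8$. For large $j$, define $F_j^+$ and $F_j^-$ by \eqref{F}, with $\varkappa$ replaced by $(\varkappa-1/j)^+$ and by $\max(\varkappa,1/j)$, respectively. These operators have Lipschitz coefficients, whose $\gamma$-H\"older constants are still at most $1$. Moreover,
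$$
F-\|M\|/j\leq F_j^-\leq F\leq F_j^+\leq F+\|M\|/j .
$$

For uniformly elliptic equations with continuous coefficients in a smooth bounded domain, the Dirichlet problem is solvable in $C(\bar G)$ for all continuous data \cite{CKLS}. Let $v_j^\pm$ solve $F_j^\pm=0$ with boundary values $g$. The function $U$ is a subsolution for $F_j^+$, and $V$ is a supersolution for $F_j^-$. Theorem \ref{thmcomp} applies to these equations, because their coefficients are Lipschitz. In view of \eqref{minG}, it gives
$$
v_j^+\geq U-\eps_1/8,\qquad v_j^-\leq V-\eps_1\big(w(X_0)+1/2\big)+\eps_1/8 .
$$
In particular, $v_j^+(X_0)-v_j^-(X_0)\geq\eps_1/4$.

By the same theorem, all the $v_j^\pm$ lie between the solutions, with data $g$, of the two extremal equations associated with $\bS_{\delta/2}$. By (A) they are locally equicontinuous in $G$. Hence a subsequence converges uniformly in $\bar G$. By the stability of viscosity solutions, the limits $v^+$ and $v^-$ solve $F=0$ and equal $g$ on $\partial G$. They differ at $X_0$, which proves (ii). \qed

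\begin{thebibliography}{99}

\bibitem{ASS} S.N. Armstrong, L. Silvestre, and C.K. Smart, Partial regularity of solutions of fully nonlinear, uniformly elliptic equations, Comm. Pure Appl. Math. 65 (2012), 1169--1184.

\bibitem{Ca} L.A. Caffarelli, Interior a priori estimates for solutions of fully non-linear equations, Ann. of Math. 130 (1989), 189--213.

\bibitem{CC} L.A. Caffarelli and X. Cabr\'e, Fully nonlinear elliptic equations, Amer. Math. Soc., Providence, RI, 1995.

\bibitem{CCKS} L. Caffarelli, M.G. Crandall, M. Kocan, and A. \'Swi\k{e}ch, On viscosity solutions of fully nonlinear equations with measurable ingredients, Comm. Pure Appl. Math. 49 (1996), 365--397.

\bibitem{Ch} B.Z. Chu, On singular sets of fully nonlinear uniformly elliptic equations, arXiv:2608.18217.

\bibitem{CIL} M.G. Crandall, H. Ishii, and P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992), 1--67.

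\bibitem{CKLS} M.G. Crandall, M. Kocan, P.-L. Lions, and A. \'Swi\k{e}ch, Existence results for boundary problems for uniformly elliptic and parabolic fully nonlinear equations, Electron. J. Differential Equations 1999, No. 24, 1--20.

\bibitem{Is} H. Ishii, On uniqueness and existence of viscosity solutions of fully nonlinear second-order elliptic PDE's, Comm. Pure Appl. Math. 42 (1989), 15--45.

\bibitem{IL} H. Ishii and P.-L. Lions, Viscosity solutions of fully nonlinear second-order elliptic partial differential equations, J. Differential Equations 83 (1990), 26--78.

\bibitem{Je} R. Jensen, The maximum principle for viscosity solutions of fully nonlinear second order partial differential equations, Arch. Rational Mech. Anal. 101 (1988), 1--27.

\bibitem{JS} R. Jensen and A. \'Swi\k{e}ch, Uniqueness and existence of maximal and minimal solutions of fully nonlinear elliptic PDE, Commun. Pure Appl. Anal. 4 (2005), 199--207.

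\bibitem{KS} S. Koike and A. \'Swi\k{e}ch, Weak Harnack inequality for fully nonlinear uniformly elliptic PDE with unbounded ingredients, J. Math. Soc. Japan 61 (2009), 723--755.

\bibitem{Kr14} N.V. Krylov, To the theory of viscosity solutions for uniformly elliptic Isaacs equations, arXiv:1404.1629.

\bibitem{Kr17} N.V. Krylov, Uniqueness for $L_p$-viscosity solutions for uniformly parabolic Isaacs equations with measurable lower order terms, arXiv:1710.09353.

\bibitem{LST} N.Q. Le, Q. Sun, and H.V. Tran, Unbounded variation solutions for uniformly elliptic equations in nondivergence form in dimension three, arXiv:2608.13380.

\bibitem{Lin} F.-H. Lin, Second derivative $L^p$-estimates for elliptic equations of nondivergent type, Proc. Amer. Math. Soc. 96 (1986), 447--451.

\bibitem{Na} N. Nadirashvili, Nonuniqueness in the martingale problem and the Dirichlet problem for uniformly elliptic operators, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 24 (1997), 537--549.

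\bibitem{NV07} N. Nadirashvili and S. Vl\u{a}du\c{t}, Nonclassical solutions of fully nonlinear elliptic equations, Geom. Funct. Anal. 17 (2007), 1283--1296.

\bibitem{NV13} N. Nadirashvili and S. Vl\u{a}du\c{t}, Singular solutions of Hessian elliptic equations in five dimensions, J. Math. Pures Appl. 100 (2013), 769--784.

\bibitem{Sa} M.V. Safonov, Nonuniqueness for second-order elliptic equations with measurable coefficients, SIAM J. Math. Anal. 30 (1999), 879--895.

\bibitem{Sw} A. \'Swi\k{e}ch, $W^{1,p}$-interior estimates for solutions of fully nonlinear, uniformly elliptic equations, Adv. Differential Equations 2 (1997), 1005--1027.

\bibitem{Tr88} N.S. Trudinger, Comparison principles and pointwise estimates for viscosity solutions of nonlinear elliptic equations, Rev. Mat. Iberoamericana 4 (1988), 453--468.

\bibitem{Tr89} N.S. Trudinger, On regularity and existence of viscosity solutions of nonlinear second order, elliptic equations, in: Partial differential equations and the calculus of variations, Vol. II, Birkh\"auser, Boston, 1989, 939--957.

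\end{thebibliography}

\end{document}
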